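# Convergence of the piecewise linear Dziuk and Barrett–Garcke–Nürnberg schemes for mean curvature flow of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Dziuk's scheme (1990) and the Barrett–Garcke–Nürnberg (BGN) scheme (2008) for mean curvature flow of closed surfaces converge in their original form: piecewise linear elements, no stabilization, and an arbitrary quasi-uniform initial triangulation. The step size must satisfy $Ch^2|\log h|^8\le\tau\le c|\log h|^{-8}$. The Hausdorff error is $O(\tau)$, and the $L^2$ errors of tangent planes and mean curvature are $O(h+\tau)$. We also prove that the mesh stays regular, and we identify the limiting motion of its vertices. The results hold for curves and surfaces in any codimension.

## 1. Introduction

### 1.1 The schemes

Let $n\in\{1,2\}$ and $N>n$. Let $\Gamma(t)\subset\mathbb R^N$, $0\le t\le T$, be a smooth family of closed, connected, embedded $n$-manifolds whose normal velocity is the mean curvature vector $H=\Delta\,\mathrm{id}$. We write $P$ and $Q$ for the tangential and normal projections.

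A discrete surface $\Gamma_h^m$ consists of flat $n$-simplices $K$ with vertices $x_j^m$. Both schemes find a continuous piecewise affine $v:\Gamma_h^m\to\mathbb R^N$ with
$$
\mathfrak m(v,\eta)+\int_{\Gamma_h^m}\nabla(\mathrm{id}+\tau v):\nabla\eta=0\tag{1}
$$
for all continuous piecewise affine $\eta$. They then set $x_j^{m+1}=x_j^m+\tau v_j$, where $v_j=v(x_j^m)$. Put $\beta_j=\frac1{n+1}\sum_{K\ni x_j}|K|$.

**Dziuk's scheme** [8] has $\mathfrak m=\langle\cdot,\cdot\rangle$. Here $\langle v,\eta\rangle$ is either the $L^2(\Gamma_h^m)$ product or its lumped version $\sum_j\beta_jv_j\cdot\eta_j$.

**The BGN scheme** has $\mathfrak m(v,\eta)=\sum_j\beta_j\mathsf Q_jv_j\cdot\eta_j$. For this scheme $\langle\cdot,\cdot\rangle$ denotes the lumped product. We allow three choices of $\mathsf Q_j$.

- For $N=n+1$, take $\mathsf Q_j=\omega_j\otimes\omega_j$, where $\omega_j$ is the $|K|$-weighted mean of the oriented unit normals $\nu_K$ around $x_j$. This is the scheme of [3] after elimination of the scalar curvature $\omega_j\cdot v_j$.
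- For $n=1$, take the projection orthogonal to $x_{j+1}-x_{j-1}$, as in [4].
- In general, take the $|K|$-weighted mean $\bar Q_j$ of the normal projections of the simplices around $x_j$.

The discrete mean curvature vector $H_h^m$ is the finite element function defined by $\langle H_h^m,\eta\rangle=\mathfrak m(v,\eta)$.

### 1.2 Previous results

For curves, the analysis of Dziuk's method is well developed [9, 18, 21]. For closed surfaces it has required high polynomial degree $k$. B. Li [14] treated the semidiscrete method with $k\ge6$, and Bai and Li [1] treated the fully discrete method with $k\ge3$.

Deckelnick and Nürnberg [6] analysed a different scheme for curves in $\mathbb R^N$ and pointed out that an error analysis of the BGN schemes was lacking. The best results for BGN are now the following.

- Bai and Li [2] treat a stabilized variant for planar curves, with $k\ge2$.
- Rao [20] treats the original scheme for planar curves, with $h\le c\tau^2$.
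- Y. Li [16] treats the original scheme for planar curves, with a uniform parameter grid and $\tau=h^2$.
- Y. Li [17] treats an exactly integrated isoparametric version for surfaces, with $k\ge6$ and $\tau\simeq h^2$.

Other convergent methods for closed surfaces discretize different systems of equations [7, 10, 11, 13, 15]. In particular, the piecewise linear result of [15] concerns a reformulation of the flow.

To my knowledge, convergence of the piecewise linear schemes (1) on general closed surfaces was not known under any relation between $\tau$ and $h$. The same holds for the BGN scheme for space curves.

### 1.3 The new result

We first define the limiting vertex velocity $V_0$ on a closed connected submanifold. For Dziuk's scheme, $V_0=H$. For BGN, $V_0$ is the minimal deformation rate velocity of Hu and Li [10], defined by
$$QV_0=H,\qquad P\Delta V_0=0 .$$
No nonzero constant vector is everywhere tangent to a closed submanifold. Poincaré's inequality therefore gives
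$$
\|\phi\|_{L^2}\le C\big(\|\nabla\phi\|_{L^2}+\|Q\phi\|_{L^2}\big).\tag{2}
$$
So the elliptic operator $-P\Delta$ is invertible on tangent fields. Hence $V_0$ exists, is unique, and depends smoothly on the submanifold. Let $X(\cdot,t):\Gamma(0)\to\Gamma(t)$ be the flow of $V_0$.

We assume the following about the initial mesh.

- Its vertices lie on $\Gamma(0)$.
- Each simplex has diameter at most $h$ and inradius at least $c_1h$.
- The closest point projection $\Gamma_h^0\to\Gamma(0)$ is a homeomorphism.

Let $X_h^m:\Gamma_h^0\to\Gamma_h^m$ be the piecewise affine map with $x_j^0\mapsto x_j^m$, and let $P_h^m$ be the tangential projection of $\Gamma_h^m$. Functions on $\Gamma(t)$ are extended constantly in the normal directions. Put
$$t_m=m\tau,\qquad \ell=1+|\log h|,\qquad \varepsilon=\frac h{\sqrt\tau}+\sqrt\tau .$$

**Theorem 1.** *There are $c_0,C>0$, depending only on the flow and on $c_1$, with the following property. If $\ell^4\varepsilon\le c_0$, then for both schemes and all $t_m\le T$:*

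*(a) Every step is uniquely solvable, $\Gamma_h^m$ is embedded, and $X_h^m$ is $C$-bi-Lipschitz on each simplex. In particular, the mesh remains shape regular and quasi-uniform.*

*(b) The errors satisfy*
$$
\operatorname{dist}_{\rm Hausdorff}(\Gamma_h^m,\Gamma(t_m))\le C\tau,\qquad \|P_h^m-P(t_m)\|_{L^\infty(\Gamma_h^m)}\le C\ell(h+\tau),
$$
$$
\|P_h^m-P(t_m)\|_{L^2(\Gamma_h^m)}+\Big(\sum_{i<m}\tau\|H_h^i-H(t_i)\|^2_{L^2(\Gamma_h^i)}\Big)^{1/2}\le C(h+\tau).
$$

*(c) The parametrizations converge: $\|X_h^m-X(\cdot,t_m)\|_{W^{1,\infty}(\Gamma_h^0)}\le C\ell^2\varepsilon$.*

For small $h$, the hypothesis covers every choice $\tau\simeq h^s$ with $0<s<2$. The smallest admissible step gives Hausdorff error $O(h^2\ell^8)$.

The theorem does not cover $\tau=O(h^2)$, and I do not know whether (a) and (b) hold there on general surface meshes. For (c), the lower bound on $\tau$ is sharp up to the logarithm, as Section 7 shows.

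### 1.4 Method

Earlier proofs for surfaces pass from an energy norm to $W^{1,\infty}$ by an inverse inequality, which requires high degree. We use instead that one implicit step smooths on the scale $\sqrt\tau\gg h$.

Suppose the distance $d$ to a suitable smooth surface is $o(\tau)$. An elliptic estimate then shows that the next surface has slope $o(\sqrt\tau)$. In a weak norm the geometric errors have size $|d|+|\nabla d|^2=o(\tau)$. Together with an energy estimate, this controls the tangential velocity, even though its equation carries a factor $\tau$. We recover the bound on $d$ by testing with a time-discrete version of Huisken's backward heat kernel [12].

Several ingredients have precedents. Measuring the error by projection at every step is due to Bai and Li [1]. Time-corrected comparison flows are used for BGN in [16, 17], and [16] contains a planar version of (15). A covariance identity for vertex normals is used in [20]. Lemma 5 uses the classical weighted norm technique; see [19].

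## 2. A corrected smooth flow

Put $\alpha=1$ for Dziuk's scheme and $\alpha=0$ for BGN, and let $\mathsf M=Q+\alpha P$. On any closed connected submanifold define $V=V_0+\tau\Delta V_0$. Since $\mathsf MV_0=H$ and $\mathsf M\Delta V_0=\Delta V_0$,
$$
\mathsf MV-\Delta(\mathrm{id}+\tau V)=-\tau^2\Delta^2V_0 .\tag{3}
$$

**Lemma 2.** *There are $\tau_0>0$ and a smooth family of embedded submanifolds $\Sigma(t,\tau)$, $(t,\tau)\in[0,T]\times[0,\tau_0]$, with $\Sigma(t,0)=\Gamma(t)$ and $\Sigma(0,\tau)=\Gamma(0)$, such that the following holds. Let $\pi(\cdot,t)$ be the closest point projection onto $\Sigma(t,\tau)$, and let $\mathbf d(x,t)=x-\pi(x,t)$. Then for $t+\tau\le T$,*
$$
\|\mathbf d(\mathrm{id}+\tau V,\,t+\tau)\|_{C^1(\Sigma(t,\tau))}\le C\tau^3 .\tag{4}
$$

*Proof.* Let $Y_0$ parametrize $\Gamma(t)$ with $\partial_tY_0=H$. Let $\Sigma(t,\tau)$ be the image of $Y=Y_0+\tau U$, where $U$ is a normal field to be chosen.

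The normal field $Q\partial_tY-H$ on $\Sigma(t,\tau)$ vanishes at $\tau=0$, so its $\tau$-derivative there is normal. The first variation formula for $H$ gives
$$
Q\partial_tY-H=\tau\mathcal LU+O(\tau^2),\qquad \mathcal LU=\partial_t^\perp U-\Delta^\perp U-\sum_{i,j}(U\cdot A_{ij})A_{ij},
$$
where $A$ is the second fundamental form of $\Gamma(t)$.

Put $\varphi(s)=\mathbf d(Y+sV,t+s)$. Then $\varphi(0)=0$ and
$$\varphi'(0)=QV-Q\partial_tY=\tau(Q\Delta V_0-\mathcal LU)+O(\tau^2).$$
Hence, in $C^1$,
$$
\varphi(\tau)=\tau^2\big[Q\Delta V_0+\tfrac12\varphi''(0)-\mathcal LU\big]_{\tau=0}+O(\tau^3).
$$
At $\tau=0$, the field $\varphi''(0)=\lim_{s\to0}2\varphi(s)/s^2$ is normal and independent of $U$. So the bracket vanishes if $U$ solves a linear parabolic system with smooth data in the normal bundle. We take its solution with $U(0)=0$. ∎

## 3. Induction hypotheses and finite element tools

Write $\Sigma^m=\Sigma(t_m,\tau)$. Let $C_*$ bound $|\nabla V|$ on all $\Sigma(t,\tau)$, and put $\Lambda=\exp(2C_*T+1)$. These two numbers depend only on the flow.

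A large number $L$ will be fixed at the end of Section 5. **Until then, all constants $C,c$ are independent of $L$.** They may depend on the flow, $c_1$ and $\Lambda$. We take $c_0=L^{-6}$ and put
$$
\lambda=\sqrt\tau,\qquad \delta=L^2\ell\varepsilon,\qquad \theta=\delta\lambda=L^2\ell(h+\tau).
$$
Then
$$
h\le\varepsilon\lambda,\qquad\lambda\le\varepsilon,\qquad \ell^3\delta\le L^{-4},\qquad L^2\ell^2\theta^2\le\varepsilon\tau .\tag{5}
$$
Every smallness requirement below follows from (5) by taking $L$ large.

The induction hypotheses at level $m$ are:

- **(H1)** $X_h^m$ is $\Lambda$-bi-Lipschitz on each simplex.
- **(H2)** $\Gamma_h^m$ is embedded and equals $\{y+d^m(y):y\in\Sigma^m\}$. Here $d^m$ is a Lipschitz normal field with $D_m:=\|d^m\|_\infty\le\lambda\theta$ and $\|\nabla d^m\|_\infty\le\theta$.
- **(H3)** $D_m\le L\varepsilon\tau$.

They hold for $m=0$, because $D_0\le Ch^2$ and $\|\nabla d^0\|_\infty\le Ch$. In the rest of this section we assume (H1) and (H2) and drop the index $m$.

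**Notation.** We identify functions on $\Gamma_h$ and on $\Sigma$ through the map $\mathrm{id}+d$, whose inverse is $\pi$. Gradients, the $L^p$ and $W^{1,p}$ norms $\|\cdot\|_p$ and $\|\cdot\|_{1,p}$, the $L^2$ product $(\cdot,\cdot)$, and $a(\phi,\eta)=(\nabla\phi,\nabla\eta)$ all refer to $\Sigma$. The Dirichlet form of $\Gamma_h$ is $a_h$, and its normal projection is $Q_h$. The scalar finite element space is $S$, its nodes are $y_j=\pi(x_j)$, and $I_h$ is nodal interpolation. Put
$$\rho=D+\theta^2\le2\lambda\theta=2\delta\tau .$$

**Geometry.** Differentiating $Pd=0$ gives $|P\nabla d|\le CD$. Hence
$$
(P+\nabla d)^T(P+\nabla d)=P+O(\rho),\qquad Q_h=Q-\nabla d-(\nabla d)^T+O(\rho).\tag{6}
$$

On each simplex, $\pi$ and its inverse have uniformly bounded derivatives. So the usual local inverse and interpolation estimates [5] hold for $S$, and $\|\chi\|_p^p\simeq h^n\sum_j|\chi_j|^p$. Since $d$ is the restriction of the smooth function $\mathbf d$ to $\Gamma_h$,
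$$
\|d-I_hd\|_\infty+h\|\nabla(d-I_hd)\|_\infty\le Ch^2 .\tag{7}
$$
Since $n\le2$, we also have
$$
\|\eta\|_2\le C\|\eta\|_{1,1}.\tag{8}
$$

**Splitting.** For $\eta\in S^N$ put $\eta^\top=I_h(P\eta)$ and $\eta^\perp=I_h(Q\eta)$. This gives a splitting $S^N=S^\top\oplus S^\perp$ that is stable in every $W^{1,p}$.

If $\phi\in S^\perp$ and $\eta\in S^\top$, then $I_h(P\phi)=I_h(Q\eta)=0$. Affine functions have zero second derivatives, so the interpolation estimate yields
$$
\|P\phi\|_p+h\|\nabla(P\phi)\|_p\le Ch^2\|\phi\|_{1,p},\qquad \|Q\eta\|_p+h\|\nabla(Q\eta)\|_p\le Ch^2\|\eta\|_{1,p}.\tag{9}
$$

**Lemma 3.** *For $\phi,\eta\in S^N$,*
$$|a_h(\phi,\eta)-a(\phi,\eta)|\le C\rho\|\nabla\phi\|_\infty\|\nabla\eta\|_1,\tag{10}$$
$$|\langle\phi,\eta\rangle-(\phi,\eta)|\le C\rho\|\phi\|_\infty\|\eta\|_1+Ch^2\|\nabla\phi\|_\infty\|\nabla\eta\|_1,\tag{11}$$
$$|\mathfrak m(\phi,\eta)-(\mathsf M\phi,\eta)|\le C\rho\|\phi\|_{1,\infty}\|\eta\|_{1,1},\tag{12}$$
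$$|\mathfrak m(\phi,\eta)-\langle\phi,\eta\rangle|\le C\theta\|\phi\|_2\|\eta\|_2\quad\text{if }\phi\in S^\perp.\tag{13}$$

*Proof.* Estimates (10) and (11) follow from (6) and the error of the vertex quadrature rule for a product of two affine functions. They also settle (12) for Dziuk's scheme, where (13) is trivial.

For BGN we first show that $\mathsf Q_j=\bar Q_j+O(\theta^2)$. For hypersurfaces, $\bar Q_j-\omega_j\otimes\omega_j$ is the weighted mean of $(\nu_K-\omega_j)\otimes(\nu_K-\omega_j)$, and $|\nu_K-\omega_j|\le C\theta$. For curves, apply the same identity to the two unit tangents at $x_j$. Their weighted mean is parallel to $x_{j+1}-x_{j-1}$ and has length $1+O(\theta^2)$.

In particular $\mathsf Q_j=Q(y_j)+O(\theta)$, which gives (13).

The sum $\sum_j\beta_j\bar Q_j\phi_j\cdot\eta_j$ is the vertex rule applied to $\int_{\Gamma_h}Q_h\phi\cdot\eta$, and $Q_h$ is constant on each simplex. By (6), up to an error allowed in (12),
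$$\mathfrak m(\phi,\eta)=(Q\phi,\eta)-\big((\nabla d+(\nabla d)^T)\phi,\eta\big).$$
Integration by parts on $\Sigma$ bounds the last term by $CD\|\phi\|_{1,\infty}\|\eta\|_{1,1}$. ∎

**Lemma 4.** *Let $\phi\in S^\perp$, $\eta\in S^\top$, $1\le p\le\infty$ and $1/p+1/p'=1$. Then*
$$|\langle\phi,\eta\rangle|\le Ch\|\phi\|_2\|\eta\|_2,\qquad|(\phi,\eta)|\le Ch^2\|\phi\|_{1,1}\|\eta\|_{1,\infty},\tag{14}$$
$$|a(\phi,\eta)|\le C\|\phi\|_p\|\eta\|_{1,p'},\qquad|a(d,\eta)|\le C\rho\|\eta\|_{1,1}.\tag{15}$$

*Proof.* The lumped product of $\phi$ and $\eta$ is zero. For the exact products, use $|\phi\cdot\eta|\le|P\phi||\eta|+|\phi||Q\eta|$, then (9) and the inverse inequality. This proves (14).

Let $f$ be a Lipschitz normal field and $g$ a Lipschitz tangent field. Then
$$\nabla_if\cdot\nabla_ig=-(\nabla_iP)f\cdot\nabla_ig-\nabla_if\cdot(\nabla_iQ)g .$$
Integrating the last term by parts gives $|a(f,g)|\le C\|f\|_p\|g\|_{1,p'}$.

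Apply this to $a(Q\phi,P\eta)$ and $a(d,P\eta)$. By (9), the remainders are at most $Ch\|\phi\|_{1,p}\|\eta\|_{1,p'}$ and $Ch\theta\|\eta\|_{1,1}$, respectively. The inverse inequality and $h\le\theta$ give (15). ∎

For $h\le\mu\le1$ put
$$a_\mu(\phi,\chi)=\mu^{-2}(\phi,\chi)+a(\phi,\chi),\qquad |\chi|_{\mu,p}=\mu^{-1}\|\chi\|_p+\|\nabla\chi\|_p .$$

**Lemma 5.** *If $\phi\in S$ and $|a_\mu(\phi,\chi)|\le B|\chi|_{\mu,1}$ for all $\chi\in S$, then $|\phi|_{\mu,\infty}\le C\ell B$.*

*Proof.* First let $n=2$. Fix a point $y_0$ inside an element $K_0$. Let $l(\chi)$ be either $\mu^{-1}\chi(y_0)$ or a component of $\nabla\chi(y_0)$. Define $g\in S$ by $a_\mu(g,\cdot)=l$ on $S$. Since $l(\phi)=a_\mu(\phi,g)$, it suffices to show that $|g|_{\mu,1}\le C\ell$.

*An $L^2$ bound.* Hölder's inequality and the Sobolev inequality $\|f\|_q\le C\sqrt q\|f\|_{1,2}$, with $q=2\ell$, give
$$h^{-1}\|f\|_{L^2(K_0)}\le C\sqrt\ell\,\|f\|_{1,2}.\tag{16}$$
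Let $\zeta\in S$ solve $a_\mu(\zeta,\cdot)=(g,\cdot)$. Testing with $\zeta$ gives $\|\zeta\|_2\le\mu^2\|g\|_2$ and $\|\nabla\zeta\|_2\le\mu\|g\|_2$.

Moreover, $\zeta$ is the Galerkin approximation of the solution $\zeta^*$ of $(1-\Delta)\zeta^*=g+(1-\mu^{-2})\zeta$. Thus $\|\zeta^*\|_{H^2}\le C\|g\|_2$ and $\|\nabla(\zeta-\zeta^*)\|_2\le Ch\|g\|_2$.

The inverse inequality, together with (16) for $\zeta$ and $\nabla\zeta^*$, gives $|l(\zeta)|\le C\sqrt\ell\|g\|_2$. Since $l(\zeta)=\|g\|_2^2$, we obtain $\|g\|_2\le C\sqrt\ell$.

*A weighted bound.* Put
$$\psi^2=|y-y_0|^2+h^2,\qquad \chi=I_h(\psi^2g),\qquad R^2=\mu^{-2}\|\psi g\|_2^2+\|\psi\nabla g\|_2^2 .$$
On each element $K$, subtracting a constant from $\psi^2$ shows that
$$|\psi^2g-\chi|+h|\nabla(\psi^2g-\chi)|\le Ch\psi\|g\|_{L^\infty(K)} .$$
Also $|l(\chi)|\le Ch\|g\|_{L^\infty(K_0)}\le C\|g\|_2$. Using $h\le\mu$, we get
$$R^2=l(\chi)+a_\mu(g,\psi^2g-\chi)-(g\nabla g,\nabla\psi^2)\le C(1+R)\|g\|_2 .$$
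Hence $R\le C\sqrt\ell$, and $|g|_{\mu,1}\le 2\|\psi^{-1}\|_2R\le C\ell$.

For $n=1$, the same proof applies to the bilinear space $S\otimes S$ on the surface $\Sigma\times\Sigma$. The function $\phi\otimes1$ satisfies the hypothesis there, as one sees by integrating each test function over the second variable. ∎

## 4. One time step

In this section we assume (H1)–(H3) at level $m$, with $t_{m+1}\le T$.

### 4.1 Decoupling the error equation

The form $\mathfrak m$ is positive semidefinite. By (12) and (2), it is positive definite on constant vectors. So (1) has a unique solution $v$. Define
$$
w=v-I_hV,\qquad u=d+\tau w^\perp,\qquad z=I_hu,\qquad b=\|w^\top\|_{1,\infty},\qquad W=\|w^\perp\|_2,
$$
$$
F=\rho\,(1+b+\tau\|\nabla w^\perp\|_\infty)+\theta W+\|z\|_\infty .
$$

The position vector of $\Gamma_h$ is $\mathrm{id}+d\in S^N$. By (1) and (3),
$$
\begin{aligned}
\mathfrak m(w,\eta)+a(d+\tau w,\eta)={}&(a-a_h)(\mathrm{id}+d+\tau v,\eta)+(\mathsf MV,\eta)-\mathfrak m(I_hV,\eta)\\
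&+\tau a(V-I_hV,\eta)+\tau^2(\Delta^2V_0,\eta).
\end{aligned}
$$
By (10), (12) and $(h+\tau)^2\le\rho$, the right side is bounded by $CF\|\eta\|_{1,1}$. Set
$$
\mathcal N(\eta)=\langle w^\perp,\eta\rangle+a(u,\eta),\qquad \mathcal T(\eta)=\alpha(w^\top,\eta)+\tau a(w^\top,\eta).
$$
Apply (13) and (8) to $\mathfrak m(w^\perp,\eta)$, and apply (12) and (9) to $\mathfrak m(w^\top,\eta)$. This gives
$$|\mathcal N(\eta)+\mathcal T(\eta)|\le CF\|\eta\|_{1,1}\qquad(\eta\in S^N).\tag{17}$$

For $\eta\in S^\top$, Lemma 4 and (8) give
$$|\mathcal N(\eta)|\le CF\|\eta\|_{1,1}+C\tau\|w^\perp\|_p\|\eta\|_{1,p'}.\tag{18}$$
Take $\eta=w^\top$ and $p=2$. Since $\tau W\le F$, we get $\mathcal T(w^\top)\le CF\|w^\top\|_{1,2}$. By (2) and (9), $\|w^\top\|_{1,2}\le C\|\nabla w^\top\|_2$. Hence
$$\tau\|w^\top\|_{1,2}\le CF,\qquad\alpha\tau\|w^\top\|_2^2\le CF^2.\tag{19}$$

For $\eta\in S^\perp$, Lemma 4, (8) and (19) now give
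$$|\mathcal T(\eta)|\le C(h^2b+\tau\|w^\top\|_{1,2})\|\eta\|_{1,1}\le CF\|\eta\|_{1,1}.$$
Split a general $\eta$ as $\eta^\top+\eta^\perp$. Use the last bound, (17), and (18) with $p=\infty$, noting that $\tau\|w^\perp\|_\infty\le\|z\|_\infty+D\le F$. The result is
$$|\mathcal N(\eta)|+|\mathcal T(\eta)|\le CF\|\eta\|_{1,1}\qquad\text{for all }\eta\in S^N.\tag{20}$$
There is no logarithm in (19) or (20). This is essential for the Gronwall argument in Section 5.

### 4.2 Pointwise bounds

Apply Lemma 5 to the components of $w^\top$. If $\alpha=1$, take $\mu=\lambda$. If $\alpha=0$, take $\mu=1$ and bound $\tau(w^\top,\eta)$ by (19) and (8). In both cases (20) gives
$$\tau b\le C\ell F.\tag{21}$$

Next put $Z=|z|_{\lambda,\infty}$. We have
$$
a_\lambda(z,\eta)=\mathcal N(\eta)+\tau^{-1}\langle I_hd,\eta\rangle+a(I_hd-d,\eta)+\tau^{-1}\big[(z,\eta)-\langle z,\eta\rangle\big].
$$
Lemma 5, with (20), (7) and (11), gives
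$$Z\le C\ell\big(F+D/\lambda+h+(\rho+\varepsilon^2)Z\big).$$

Since $\tau w^\perp=z-I_hd$, we have $\tau\|\nabla w^\perp\|_\infty\le Z+C\theta$ and $\theta W\le C\delta(Z+D/\lambda)$. Thus
$$F\le C\rho+C\delta(\tau b+Z+D/\lambda).$$
Add the bounds for $\tau b$ and $Z$, and absorb $C\ell\delta(\tau b+Z)$. By (H3) and (5),
$$\tau b+Z\le C\ell(\rho+D/\lambda+h)\le C\ell L\varepsilon\lambda=C\theta/L.\tag{22}$$
In particular,
$$\|z\|_\infty\le\lambda\theta,\qquad\|w^\perp\|_\infty\le2\delta,\qquad\|\nabla u\|_\infty+\tau\|\nabla w\|_\infty\le C\theta.\tag{23}$$

Hence $F\le C\theta(\lambda+W)+C\delta\tau b$, and (21) lets us absorb the last term. Using also $W\le C\delta$ and (5), we obtain
$$F\le C\theta(\lambda+W),\qquad \tau b\le C\ell\delta\theta\le h+\tau.\tag{24}$$

### 4.3 Stretching of the simplices

Let $\xi$ be a unit vector tangent to a simplex of $\Gamma_h^m$. Then $|Q\xi|\le C\theta$.

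We have $P\nabla w^\perp=\nabla(Pw^\perp)-(\nabla P)w^\perp$. By (9) and the inverse inequality, this is bounded by $C\|w^\perp\|_\infty$. So
$$|P\partial_\xi w|\le C(\delta+b).\tag{25}$$
Also $|\partial_\xi I_hV|\le C_*+C\delta$, $\tau|\partial_\xi w|\le C\theta$ and $\theta^2=\delta^2\tau$. Expanding the square gives
$$\big||\xi+\tau\partial_\xi v|^2-1\big|\le\tau(2C_*+C\delta+Cb)\le\tfrac12 .\tag{26}$$

### 4.4 The new surface

The point $y+d(y)$ moves to $y+\tau V(y)+e(y)$, where
$$e=u+\tau w^\top+\tau(I_hV-V).$$
By (7) and (22)–(24),
$$\|e\|_\infty\le C\tau(1+b),\qquad\|e\|_{1,\infty}\le C\theta/L,\qquad|e|+|\nabla e|\le|\nabla u|+C(h+\tau).\tag{27}$$

Define $\tilde d$ and $r$ on $\Sigma^m$ by
$$\tilde d=\mathbf d(\mathrm{id}+\tau V+e,\,t_{m+1})=Qe+r .$$
The derivative of $\mathbf d(\cdot,t_{m+1})$ at $y+\tau V(y)$ is $Q(y)+O(\tau)$ in $C^1(\Sigma^m)$. Taylor's formula in $e$ and (4) therefore give
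$$|r|\le C\tau^3+C(\tau+|e|)|e|,\qquad|\nabla r|\le C\tau^3+C(\tau+|e|)(|e|+|\nabla e|).\tag{28}$$
Thus $\|\tilde d\|_{1,\infty}\le C\theta/L$.

The map $\Psi=\mathrm{id}+\tau V+e-\tilde d$ sends $\Sigma^m$ into $\Sigma^{m+1}$. The difference $\Psi-\mathrm{id}$ has Lipschitz constant at most $C\theta$, so $\Psi$ is 2-bi-Lipschitz. It is onto, by invariance of domain and connectedness. Therefore $\Gamma_h^{m+1}$ is embedded, and it is the normal graph of $d^{m+1}=\tilde d\circ\Psi^{-1}$.

At the nodes, $e_j=z_j+\tau w_j^\top$ and $|z_j|\le\tau$. Consequently
$$d_j^{m+1}=z_j+r_j,\qquad|r_j|\le C\big(\tau^3+\tau|z_j|+\tau^2|w_j^\top|+\tau^2b^2\big)\le C\theta^2,\tag{29}$$
$$|y_j^{m+1}-y_j^m|\le C\tau(1+b)\le C\theta.\tag{30}$$
By (26), the new simplices have diameter at most $Ch$. So $D_{m+1}$ differs from $\max_j|d_j^{m+1}|$ by $O(h^2)$, and
$$\big|D_{m+1}-\|z\|_\infty\big|\le C\theta^2.\tag{31}$$
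We conclude that $D_{m+1}\le C(L^{-1}+\delta)\lambda\theta$ and $\|\nabla d^{m+1}\|_\infty\le C\theta/L$. For large $L$, **(H2) holds at level $m+1$.**

### 4.5 An energy inequality

Put $E_m=\|\nabla d^m\|_{L^2(\Sigma^m)}$. We have the identity
$$\tau\mathcal N(w^\perp)=\tau\langle w^\perp,w^\perp\rangle+\tfrac12\big(\|\nabla u\|_2^2-E_m^2+\tau^2\|\nabla w^\perp\|_2^2\big).$$
By (20), the left side is at most $C\tau F(W+\|\nabla w^\perp\|_2)$. Young's inequality gives
$$\|\nabla u\|_2^2+c\tau W^2\le E_m^2+CF^2.\tag{32}$$

Next, $\tilde d-u=r-\tau Pw^\perp+\tau Qw^\top+\tau Q(I_hV-V)$. By (9), (27) and (28),
$$\|\nabla(\tilde d-u)\|_2\le C\tau W+C\tau(1+b)(\|\nabla u\|_2+h+\tau).$$
By (26), and by (6) at both levels, $\Psi$ changes lengths of tangent vectors by a factor $1+O(\tau(1+b))$. Hence
$$E_{m+1}\le\|\nabla u\|_2+C\tau W+C\tau(1+b)(\|\nabla u\|_2+h+\tau).$$
Square this, apply Young's inequality, and use (32). With a smaller $c$,
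$$E_{m+1}^2+c\tau W^2\le E_m^2+C\tau(1+b)\big(E_m^2+(h+\tau)^2\big)+CF^2.\tag{33}$$

## 5. Closing the induction

Let $t_k\le T$, and assume (H1)–(H3) for all $m<k$. Section 4.4 gives (H2) at level $k$. We write $b_m,W_m,F_m$ for the quantities of step $m$.

### 5.1 The mesh

We have $E_m\le C\theta$. By (24) and (21),
$$F_m^2\le C\tau\theta^2+C\delta^2\tau W_m^2,\qquad\tau b_m\theta^2\le C\ell F_m\theta^2\le CF_m^2+C\tau\theta^2 .$$
Sum (33) over $m<k$ and absorb the terms $C\delta^2\tau W_m^2$. Then use $b_m\le C\ell\delta(1+W_m/\lambda)$, which also follows from (21) and (24). We obtain
$$\sum_{m<k}\tau W_m^2\le C\theta^2,\qquad\sum_{m<k}\tau b_m^2\le C\ell^2\delta^2.\tag{34}$$
By (26), the logarithm of the length of any vector tangent to a simplex has changed by at most $2C_*T+C\ell\delta\le\log\Lambda$. **This proves (H1) at level $k$.**

Put $q_m=\theta^2+\lambda\theta b_m+\theta W_m$. By (23), (31) and (34),
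$$F_m+(1+b_m)D_{m+1}\le C(D_m+D_{m+1}+q_m),\qquad\Big(\sum_{m<k}\tau q_m^2\Big)^{1/2}\le C\ell\theta^2.\tag{35}$$

### 5.2 A discrete backward heat kernel

Define $\sigma$ by $\sqrt\sigma=\lambda/(L^2\ell)$. By (5),
$$\theta\sqrt\sigma=\varepsilon\tau,\qquad h\le\theta\le L^{-2}\sqrt\sigma.\tag{36}$$
Choose $y_*\in\Sigma^k$ with $|d^k(y_*)|=D_k$. For $x\in\mathbb R^N$ and $i\ge1$ put
$$G_s(x)=(4\pi s)^{-n/2}e^{-|x-y_*|^2/(4s)},\qquad\gamma_i(s)=\frac{s^{i-1}e^{-s/\tau}}{\tau^i(i-1)!},$$
$$g_0=G_\sigma,\qquad g_i=\int_0^\infty G_{s+\sigma}\,\gamma_i(s)\,ds,\qquad\dot g_i=\int_0^\infty\partial_sG_{s+\sigma}\,\gamma_i(s)\,ds .$$
Integration by parts in $s$ gives the exact relation
$$g_i-g_{i-1}=\tau\dot g_i.\tag{37}$$

**Moments.** Let $M_i(p)=\int_0^\infty(s+\sigma)^{-p/2}\gamma_i\,ds$ for $i\ge1$, and let $M_0(p)=\sigma^{-p/2}$. Put $\kappa_1=\sigma^{-1/2}$ and $\kappa_i=t_i^{-1/2}$ for $i\ge2$.

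The $\gamma_i$ are probability densities with $\sum_{i\ge1}\tau\gamma_i\equiv1$. They satisfy $\int s^{-p}\gamma_i\,ds\le Ct_i^{-p}$ for $p\in\{\frac12,\frac32\}$ and $i>p$. Therefore
$$1+M_{i-1}(1)+M_i(1)+t_iM_i(3)\le C\kappa_i\qquad(1\le i\le k),\tag{38}$$
$$\sum_{i=1}^k\tau M_i(2)\le C\ell,\qquad\sum_{i=1}^k\tau M_i(3)\le\frac2{\sqrt\sigma},\qquad\sum_{i=1}^k\tau\kappa_i^2\le CL^4\ell^2.\tag{39}$$

**Integral bounds.** For a function $f$ on $\mathbb R^N$ define
$$[f]=\max_m\int_{\Sigma^m}\ \sup_{|x-y|\le\sqrt\sigma}|f(x)|\,dy .$$
A ball of radius $R$ meets $\Sigma^m$ in measure at most $CR^n$. So the ambient derivatives of the kernels satisfy
$$[\partial^pg_i]\le CM_i(p)\quad(p\le2),\qquad[\partial^p\dot g_i]\le CM_i(p+2)\quad(p\le1).\tag{40}$$
By (30) and (36), element diameters and nodal displacements are at most $\sqrt\sigma/2$. Hence $[\cdot]$ controls all the nodal sums and interpolation errors below.

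**The heat equation defect.** Let $m=k-i$. On $\Sigma^m$, direct differentiation gives
$$\partial_sG_s-\Delta G_s=\frac{|Q(y)(y-y_*)|^2}{4s^2}\,G_s-H\cdot\partial G_s .$$
Since $\operatorname{dist}(y_*,\Sigma^m)\le Ct_i$, we have $|Q(y)(y-y_*)|\le C(|y-y_*|^2+t_i)$. Use this for one factor of the square, and bound the other by $|y-y_*|$. The right side then has $L^1$ norm at most $C(s^{-1/2}+t_is^{-3/2})$. By (38),
$$\|\dot g_i-\Delta g_i\|_{L^1(\Sigma^{k-i})}\le C\kappa_i.\tag{41}$$

### 5.3 The maximum norm estimate

Pairings of a vector function with a scalar function are taken componentwise. Using the product and the interpolation of level $m$, put
$$J_m=\langle I_hd^m,I_hg_{k-m}\rangle\in\mathbb R^N .$$
Then $|J_0|\le CD_0\le C\varepsilon\tau$.

At level $k$ we have $\langle1,I_hG_\sigma\rangle\ge c$. The Lipschitz bound on $d^k$ gives
$$|\langle I_hd^k-d^k(y_*),I_hG_\sigma\rangle|\le C\theta\sqrt\sigma .$$
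By (36),
$$D_k\le C|J_k|+C\varepsilon\tau.\tag{42}$$

Fix $m<k$ and put $i=k-m$. In the following computations all forms are those of level $m$.

**Change of mesh.** Let $\hat d\in S^N$ have the nodal values $d_j^{m+1}$. By (26), the measures of the simplices change by factors $1+O(\tau(1+b_m))$. Together with (30), (40) and (38), this gives
$$|J_{m+1}-\langle\hat d,I_hg_{i-1}\rangle|\le C\tau\kappa_i(1+b_m)D_{m+1}.$$
By (8), $\|I_hg_{i-1}\|_2\le C\kappa_i$. So (29) and (19) give
$$
|\langle\hat d-z,I_hg_{i-1}\rangle|\le C\big(\tau^3+\tau\|z\|_\infty+\tau^2\kappa_i\|w^\top\|_2+\tau^2b_m^2\big)\le C\tau\kappa_iF_m+C\tau^2b_m^2 .
$$

**The diffusion step.** By (37) and $z=I_hd+\tau w^\perp$,
$$
\begin{aligned}
\frac{\langle z,I_hg_{i-1}\rangle-J_m}\tau&=\langle w^\perp,I_hg_i\rangle-\langle z,I_h\dot g_i\rangle\\
&=\mathcal N(I_hg_i)+(u,\Delta g_i-\dot g_i)+a(u,g_i-I_hg_i)+\big[(u,\dot g_i)-\langle z,I_h\dot g_i\rangle\big].
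\end{aligned}
$$
We estimate the four terms.

- The first is at most $C\kappa_iF_m$, by (20), (40) and (38).
- The second is at most $C\kappa_iF_m$, by (41) and $\|u\|_\infty\le\|z\|_\infty+Ch^2\le CF_m$.
- The third is at most $C\theta h(M_i(1)+M_i(2))\le C\kappa_iF_m+C\theta^2M_i(2)$, by (23) and (40).
- The fourth equals $(u-z,\dot g_i)+(z,\dot g_i-I_h\dot g_i)+[(z,I_h\dot g_i)-\langle z,I_h\dot g_i\rangle]$. By (7), (11), (22) and (40), it is at most $C\theta^2M_i(2)+Ch\lambda\theta M_i(3)$.

**Summation.** Combining these bounds with (35),
$$
|J_{m+1}-J_m|\le C\tau\kappa_i(D_m+D_{m+1}+q_m)+C\tau^2b_m^2+C\tau\theta^2M_i(2)+C\tau h\lambda\theta M_i(3).
$$
Sum over $m<k$. By the Cauchy–Schwarz inequality, (34), (35) and (39), the terms without $D_m$ and $D_{m+1}$ contribute at most
$$C\big(L^2\ell^2\theta^2+\ell^2\theta^2+\ell\theta^2+h\lambda\theta/\sqrt\sigma\big)\le C\varepsilon\tau .$$
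The last inequality uses (5) and (36). For $i=1$, (H2) gives
$$\tau\kappa_1(D_{k-1}+D_k)\le2\tau\lambda\theta/\sqrt\sigma\le2\varepsilon\tau .$$
With (42), we conclude that
$$D_k\le C\varepsilon\tau+C\sum_{m<k}\frac{\tau D_m}{\sqrt{t_k-t_m}}.\tag{43}$$

The same inequality holds at every earlier level. Choose $B$ with $C\int_0^\infty s^{-1/2}e^{-Bs}\,ds\le\frac12$. Then (43) gives $\max_{m\le k}e^{-Bt_m}D_m\le2C\varepsilon\tau$. Hence $D_k\le C'\varepsilon\tau$, with $C'$ independent of $L$.

Now fix $L\ge C'$, large enough for the finitely many smallness requirements above. **Then (H3) holds at level $k$**, and the induction is complete.

## 6. Proof of Theorem 1

From now on, constants may depend on $L$.

**(a)** This follows from (H1), (H2) and Section 4.1.

**(b)** The submanifold $\Sigma^m$ is $O(\tau)$-close to $\Gamma(t_m)$ in every $C^p$ norm. So the first two estimates follow from (H3), (H2) and (6).

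By (35), (H3) and (5),
$$\sum_mF_m^2\le C\tau^{-1}(\varepsilon^2\tau^2+\ell^2\theta^4)\le C\varepsilon^2\tau=C(h+\tau)^2 .$$
Also $\sum_m\tau(1+b_m)^2\le C$ and $E_0\le Ch$. Gronwall's inequality applied to (33), together with (19), gives
$$\max_mE_m^2+\sum_m\tau\big(W_m^2+\alpha\|(w^m)^\top\|_2^2\big)\le C(h+\tau)^2.\tag{44}$$
With (6), this proves the $L^2$ estimate for $P_h^m$.

For Dziuk's scheme, $H_h^m=I_hV+w$ and $V=H+O(\tau)$. So (44) gives the curvature estimate.

For BGN, the nodal values of $H_h^m$ are
$$\mathsf Q_jv_j=(QV)(y_j)+w_j^\perp+(\mathsf Q_j-Q(y_j))v_j .$$
Here $QV=H+O(\tau)$ and $|v_j|\le C(1+b_m)$. By (6) and the proof of Lemma 3,
$$h^n\sum_j|\mathsf Q_j-Q(y_j)|^2\le C(E_m+h+\rho)^2\le C(h+\tau)^2 .$$
Again (44) gives the curvature estimate.

**(c)** Let $\bar V(x,t)$ be the normal extension of the field $V_0$ of $\Gamma(t)$, cut off smoothly away from $\Gamma(t)$. Near $\Sigma^m$ we have $V\circ\pi=\bar V(\cdot,t_m)+O(\tau)$ in $C^1$. By (23),
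$$x_j^{m+1}=x_j^m+\tau\bar V(x_j^m,t_m)+O(\tau(\delta+b_m)).$$
Gronwall's inequality and (34) give $|x_j^m-X(x_j^0,t_m)|\le C\ell\delta$.

Now fix a simplex of $\Gamma_h^0$, one of its vertices $x_j^0$, and a unit vector $\xi$ tangent to it. Put
$$\zeta^m=\partial_\xi X_h^m-\nabla X(x_j^0,t_m)\xi ,$$
so that $|\zeta^0|\le Ch$. Let $P_m,Q_m$ be the projections of $\Sigma^m$ at $y_j^m$.

The two terms of $\zeta^m$ are tangent to $\Gamma_h^m$ and to $\Gamma(t_m)$, at points a distance $O(\ell\delta)$ apart. Hence $|Q_m\zeta^m|\le C\ell\delta$. By (30), $|P_{m+1}-P_m|\le C\tau(1+b_m)$. By (25) and $\partial_t\nabla X=(\partial\bar V)\nabla X$,
$$|P_m(\zeta^{m+1}-\zeta^m)|\le C\tau(|\zeta^m|+\ell\delta+b_m).$$
Therefore
$$|P_{m+1}\zeta^{m+1}|\le|P_m\zeta^m|+C\tau(1+b_m)(|\zeta^m|+|\zeta^{m+1}|)+C\tau(\ell\delta+b_m).$$
Gronwall's inequality and (34) give $|\zeta^m|\le C\ell\delta\le C\ell^2\varepsilon$. Finally, $X$ and its gradient vary by $O(h)$ over a simplex. This proves (c). ∎

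## 7. A lower bound on the step size is necessary for (c)

**Proposition 6.** *Let $\Gamma(0)$ be the unit circle in $\mathbb R^2$, and let $0<T<\frac12$. Let $\Gamma_h^0$ be an inscribed $2J$-gon whose edge lengths alternate between $h$ and $h/2$. Suppose that $h,\tau\to0$ and that the BGN solutions satisfy*
$$\max_{t_m\le T}\|X_h^m-X(\cdot,t_m)\|_{W^{1,\infty}}\to0 .$$
*Then $h^2/\tau\to0$.*

*Proof.* Here $V_0=H$, and $X(\cdot,t)$ is a dilation. The assumed convergence makes the vertex normals span $\mathbb R^2$. So every step is uniquely solvable and preserves the dihedral symmetry of the polygon.

Each edge stays perpendicular to its axis of symmetry. Hence the exterior angles remain $\pi/J$. The convergence also implies that the ratio $r_m$ of the two edge lengths tends to $2$, uniformly in $m$.

Put $s=\cos(\pi/J)$. Test (1) with the function that equals $x_{j+1}^m-x_{j-1}^m$ at $x_j^m$ and vanishes at the other vertices. This vector is orthogonal to $\omega_j$, so the mass term vanishes. What remains is
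$$r_{m+1}=r_m\frac{1+sr_m}{r_m+s},\qquad\text{that is,}\qquad r_{m+1}-1=(r_m-1)\Big(1-\frac{(1-s)r_m}{r_m+s}\Big).$$
Since $r_0=2$, it follows that
$$0\le r_m-1\le e^{-m(1-s)/2}\le e^{-cmh^2}.$$
Take $m=\lfloor T/\tau\rfloor$. Then $r_m\to2$ forces $h^2/\tau\to0$. ∎

## References

1. G. Bai, B. Li, *A new approach to the analysis of parametric finite element approximations to mean curvature flow*, Found. Comput. Math. 24 (2024).
2. G. Bai, B. Li, *Convergence of a stabilized parametric finite element method of the Barrett–Garcke–Nürnberg type for curve shortening flow*, Math. Comp. 94 (2025).
3. J. W. Barrett, H. Garcke, R. Nürnberg, *On the parametric finite element approximation of evolving hypersurfaces in $\mathbb R^3$*, J. Comput. Phys. 227 (2008).
4. J. W. Barrett, H. Garcke, R. Nürnberg, *Numerical approximation of gradient flows for closed curves in $\mathbb R^d$*, IMA J. Numer. Anal. 30 (2010).
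5. S. C. Brenner, L. R. Scott, *The Mathematical Theory of Finite Element Methods*, 3rd ed., Springer, 2008.
6. K. Deckelnick, R. Nürnberg, *Discrete anisotropic curve shortening flow in higher codimension*, arXiv:2310.02138.
7. K. Deckelnick, V. Styles, *Error analysis of a finite element scheme for parametric mean curvature flow based on the DeTurck trick*, arXiv:2605.21445.
8. G. Dziuk, *An algorithm for evolutionary surfaces*, Numer. Math. 58 (1990).
9. G. Dziuk, *Convergence of a semi-discrete scheme for the curve shortening flow*, Math. Models Methods Appl. Sci. 4 (1994).
10. J. Hu, B. Li, *Evolving finite element methods with an artificial tangential velocity for mean curvature flow and Willmore flow*, Numer. Math. 152 (2022).
11. T. Huang, B. Li, R. Tang, *A convergent finite element method with minimal deformation rate for mean curvature flow*, arXiv:2602.14405.
12. G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).
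13. B. Kovács, B. Li, C. Lubich, *A convergent evolving finite element algorithm for mean curvature flow of closed surfaces*, Numer. Math. 143 (2019).
14. B. Li, *Convergence of Dziuk's semidiscrete finite element method for mean curvature flow of closed surfaces with high-order finite elements*, SIAM J. Numer. Anal. 59 (2021), with an erratum by G. Bai and B. Li.
15. B. Li, R. Tang, *Dynamic Ritz projection of mean curvature flow and optimal $L^2$ convergence of parametric FEM*, SIAM J. Numer. Anal. 63 (2025).
16. Y. Li, *Convergence of the original BGN method for mean curvature flow*, arXiv:2609.25402.
17. Y. Li, *Convergence of isoparametric BGN methods for mean curvature flow of closed surfaces with high-order finite elements*, arXiv:2610.08972.
18. P. Pozzi, *Anisotropic curve shortening flow in higher codimension*, Math. Methods Appl. Sci. 30 (2007).
19. R. Rannacher, R. Scott, *Some optimal error estimates for piecewise linear finite element approximations*, Math. Comp. 38 (1982).
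20. Q. Rao, *Tangential stability and fully discrete convergence of the classical BGN scheme for curve shortening flow*, arXiv:2609.21868.
21. C. Ye, J. Cui, *Convergence of Dziuk's fully discrete linearly implicit scheme for curve shortening flow*, SIAM J. Numer. Anal. 59 (2021).
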